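\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}\newcommand\CC{\mathbb C}\newcommand\ZZ{\mathbb Z}
\newcommand\gra{\mathfrak a}\newcommand\grg{\mathfrak g}
\newcommand\calH{\mathcal H}\newcommand\calO{\mathcal O}
\newcommand\calA{\mathcal A}\newcommand\calL{\mathcal L}
\newcommand\al{\alpha}\newcommand\lam{\lambda}\newcommand\Lam{\Lambda}
\newcommand\ka{\kappa}\newcommand\ep{\varepsilon}
\newcommand\la{\langle}\newcommand\ra{\rangle}
\newcommand\aff{\mathrm{aff}}\newcommand\fin{\mathrm{fin}}
\newcommand\Ad{\operatorname{Ad}}\newcommand\Var{\operatorname{Var}}
\newcommand\Tr{\operatorname{Tr}}
\renewcommand\Re{\operatorname{Re}}\renewcommand\Im{\operatorname{Im}}
\newcommand\tu{\tilde u}\newcommand\bw{\mathbf w}

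\begin{document}
\title[The Satake isomorphism at the real place]{The Satake isomorphism for affine Kac-Moody groups at the real place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a spherical Hecke algebra to a split untwisted affine Kac-Moody group over $\RR$. It consists of invariant measures on the completed symmetric space with a prescribed central character. For every real shifted level $\ka$ with $|\ka|>h^\vee$ we classify these measures, show that they commute, and prove a Satake isomorphism with an algebra of Weyl-invariant entire functions. We also obtain affine versions of Harish-Chandra's integral formula, of the Gindikin-Karpelevich formula and of the spherical inversion formula.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Spherical Hecke algebras}
Let $G$ be a split semi-simple group over a local field and $K$ its standard maximal compact subgroup. Unramified Langlands duality rests on a description of the convolution algebra of $K$-bi-invariant measures in terms of the dual group. Over a non-archimedean field this is Satake's theorem. Over $\RR$ it is due to Harish-Chandra, Helgason and Gangolli (cf.\ \cite{He}). The algebra is commutative, its elements are superpositions of the invariant measures on double cosets, and the spherical transform turns them into Weyl-invariant entire functions on the Cartan subalgebra of the dual Lie algebra.

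\subsection{The affine case}
Braverman and Kazhdan \cite{BK} proposed to build a Langlands theory for the affine Kac-Moody group $G_\aff$, and proved the Satake isomorphism for it over non-archimedean fields. Their theorem was extended to all Kac-Moody groups in \cite{GR} and made explicit in \cite{BKP}. Automorphic forms on $G_\aff$ over $\mathbb Q$ have been studied by Garland \cite{Ga1,Ga2}, but to our knowledge there has been no Hecke algebra at the real place. Indeed, the survey \cite{BK2} names the archimedean places as the source of the extra difficulty over number fields. Over a $p$-adic field convolution is defined by counting cosets. Over $\RR$ one has to integrate over $K$, which is infinite-dimensional and has no Haar measure.

\subsection{The Hecke algebra over $\RR$}
Let $X$ be the quotient by $K$ of the formal completion of $G_\aff(\RR)$. Fix $l>0$ and put $\ka=l+h^\vee$, where $h^\vee$ is the dual Coxeter number. We define $\calH$ as the convolution algebra of $K$-invariant measures on $X$ twisted by the central character of level $l$. The number $l$ replaces the formal variable $v$ of \cite{BK}. The algebra is graded by a real number $\tau$, which records loop rotation.

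It is not evident that $\calH$ contains anything besides the multiples of its unit. We construct a substitute for the Haar measure of $K$, and from it an \emph{orbital measure} $\mu_x$ for each dominant $x$ of positive level. We then show that every element of $\calH$ of positive degree is a unique superposition of the $\mu_x$, and that there are no elements of negative degree. So the semigroup which enters the definition in \cite{BK} appears here as a conclusion.

\subsection{The Satake isomorphism}
The Satake transform of $\mu\in\calH_\tau$ is a $W_\aff$-invariant function of a weight $\Lam$ of level $\ka$, that is, of an element of the Cartan subalgebra of the dual affine Lie algebra. It has the form $e^{\tau(\Lam,\Lam)/2\ka}\widehat\mu(\lam)$, where $\lam$ is the finite part of $\Lam$ and $\widehat\mu$ is periodic and entire. Our main result, Theorem \ref{main}, says that this transform is injective, and that its image contains every such function with Gaussian decay in the imaginary directions. The functions $e^{\tau(\Lam,\Lam)/2\ka}$ come from a semigroup of positive measures $\gamma_\tau$, the heat kernel of $X$. After inverting these we get an isomorphism
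$$\calH[\gamma^{-1}]\simeq\CC[\RR]\otimes\calO,$$
where $\calO$ is the algebra of $W\ltimes\ka Q^\vee$-invariant entire functions of at most Gaussian growth. A duality carries the theorem to $\ka<-h^\vee$, where Garland's Eisenstein series converge. They are eigenfunctions of our algebra (cf.\ \S\ref{negative}).

\subsection{Related work}
For \emph{complex} loop groups Pickrell \cite{Pi1} obtained a bi-invariant measure of level $0$ as a limit of Wiener measures, using \cite{MM}. He proposed to reach other levels by weighting Wiener measure with a regularized Toeplitz determinant. He also conjectured a product structure in root subgroup coordinates and an affine $c$-function formula (cf.\ \cite{Pi2}). Baverez \cite{Ba} constructs one-sided measures of positive level in the complex case. Section \ref{haar} follows Pickrell's proposal, and Lemma \ref{peel} is suggested by his conjectures. The new step in Section \ref{haar} is the proof that the weight does not destroy asymptotic invariance. It is an argument in the spirit of the Mermin-Wagner theorem.

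Radial parts of affine Casimir operators were computed algebraically in \cite{EFK} and, for the Chevalley involution of $\widehat{\mathfrak{sl}}_2$, in \cite{Ko}. A linear counterpart of our theory, for coadjoint orbits, is due to I.~Frenkel \cite{Fr} and Defosseux \cite{De}. Our proof of injectivity uses the logarithmic convexity method of Agmon and Nirenberg. The inversion formula is modelled on the classical Paley-Wiener theorem.

\subsection{Further questions}
We do not treat the levels $|\ka|\le h^\vee$ or the complex place. Also, Theorem \ref{main} identifies the image of the ideal generated by the $\gamma_\tau$, but it gives no growth condition characterizing the image of all of $\calH_\tau$.

\subsection{Organization of the paper}
Section \ref{general} contains the definitions and an example. The results are stated in Section \ref{results}. We construct the Haar measure in Section \ref{haar} and study orbital measures in Section \ref{orbital}. Injectivity is proved in Section \ref{heat} and the inversion formula in Section \ref{inversion}.

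\section{Generalities on real loop groups}\label{general}

\subsection{Notation}\label{notation}
Let $G$ be a split, simply connected, almost simple group of rank $r$ over $\RR$. Let $\gra\subset\grg$ be a split Cartan subalgebra, with positive roots $\Delta_+$, Weyl group $W$ and coroot lattice $Q^\vee$. Let $G_c\subset G(\CC)$ be the compact form and $K_\fin=G_c\cap G(\RR)$.

For $\grg_\aff=\grg[z,z^{-1}]\oplus\RR\delta\oplus\RR d$ we follow \cite{Kac}, except that $\grg z^n$ consists of \emph{negative} root vectors for $n>0$. Thus $L=-d$ is the energy operator and $e^{\tau d}u(z)e^{-\tau d}=u(e^{-\tau}z)$. We identify $\gra_\aff=\RR d\oplus\gra\oplus\RR\delta$ with its dual by the normalized form. The central element $\delta$ becomes the null root, and $d$ becomes the fundamental weight $\omega_0$. For $x=\tau d+h+s\delta$ we call $\tau$ the level and $h$ the finite part of $x$; we have $(x,x)=|h|^2+2\tau s$. We take $(\omega_i,d)=0$ and $\rho=\sum_{i=0}^r\omega_i$.

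Unless stated otherwise, $\al$ runs over the positive affine roots with multiplicity, and $n_\al=(\al,d)$. Let $*$ be the Chevalley anti-involution. Choose dual bases $e_\al$ and $f_\al=e_\al^*$ of the root spaces, so that $[e_\al,f_\al]=\al$, and put
$$p_\al=e_\al+f_\al,\qquad q_\al=e_\al-f_\al .$$
Let $V_\nu$ be the real integrable module of highest weight $\nu$, with its positive contravariant form. Write $V_i=V_{\omega_i}$, with unit highest vector $v_i$.

For a real root $\al$ let $K_\al=\{k_\al(t)\}$ be the rotation group in the corresponding $SL_2(\RR)$. The group $K$ is generated by the $K_i=K_{\al_i}$. The $K_\fin$-conjugates of root vectors span $\grg$. Hence every $f_\al$ is a linear combination, with bounded coefficients, of boundedly many $K_\fin$-conjugates of vectors $f_\beta$ with $\beta$ real and $n_\beta=n_\al$. In particular, every $q_\al$ is a combination of generators of circle subgroups of $K$.

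\subsection{The spaces $X$ and $Y$}\label{XY}
Let $\widehat G$ be the central extension of $G(\RR((z)))\rtimes e^{\RR d}$. Let $U$ be the pro-unipotent subgroup attached to the $f_\al$, let $A=\exp\gra_\aff$ and $B=UA$. By the Iwasawa decomposition \cite{Ga1}, $X=\widehat G/K$ is identified with $B$, and $Kv_i$ spans $V_i$. For $y=ue^x$ put $\Phi_\nu(y)=e^{(\nu,x)}$; thus $\Phi_{\omega_i}(y)=\|y^*v_i\|$. Let $X_\tau$ be the set where $x$ has level $\tau$.

A point $y\in X$ is determined by its \emph{Gram forms} $w\mapsto\|y^*w\|^2$ on the $V_\nu$, and the topology of $X$ is that of pointwise convergence of these forms. By the Gauss decomposition \cite{KP}, every family of positive definite forms compatible with tensor products arises in this way.

Let $U_1$ be the kernel of $G(\RR[[z]])\to G(\RR)$. For $u\in U_1$ put $J_\al(u)=\la uv_0,f_\al v_0\ra$. Since $J_\al(u)=(\Ad(u)d,e_\al)$, we have
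\begin{equation}\label{J}
zu'u^{-1}=\sum J_\al f_\al,\qquad L\,uv_0=\sum J_\al f_\al\,uv_0 .
\end{equation}
So the $J_\al$ with $n_\al>0$ are coordinates on $U_1$, and $u$ converges on any disc on which $\sum J_\al f_\al$ does.

Let $Y$ be the set of formal products $g=um\tu^*$ with $u,\tu\in U_1$ and $m\in G(\RR)$. Such a product has well-defined matrix coefficients, and $\la gv_0,v_0\ra=1$. If $k\in K$ and $\la kgv_0,v_0\ra\ne0$, then $kg\in\RR^\times Y$, where $\RR^\times$ is the center. For $n_\al=n_\beta=1$ we have
$$\la gf_\al v_0,f_\beta v_0\ra=J_\al(\tu)J_\beta(u)+\la mf_\al v_0,f_\beta v_0\ra .$$
Therefore a family of probability measures on $Y$ is tight as soon as each matrix coefficient of $V_0$ is tight. The same holds on $X$ modulo the center, for bounded $\tau$ and the coefficients of $yy^*/\|y^*v_0\|^2$.

\subsection{Analytic loops}\label{analytic}
Let $G^\omega$ be the central extension of the group of real loops holomorphic near $|z|=1$, and let $K^\omega=\{k\in G^\omega:k^*k=1\}$. A vector in the Hilbert completion of $V_\nu$ is \emph{analytic} if it lies in the domain of $e^{\ep L}$ for some $\ep>0$. We use the following standard facts (cf.\ \cite{GW} and \cite[Ch.~8]{PS}).

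a) $G^\omega$ acts continuously on analytic vectors, compatibly with $*$ and with tensor products. The operator $ge^x$ is bounded if $g\in G^\omega$ and $x$ has positive level. Also $\|(1+L)^kf_\al w\|\le C_k(1+n_\al)^{k+1}\|(1+L)^{k+1/2}w\|$, and likewise for $e_\al$.

b) $G^\omega=(B\cap G^\omega)K^\omega$. The vectors of the cone $\mathcal C=\RR^\times K^\omega v_0$ which are not orthogonal to $v_0$ are the multiples of $uv_0$ with $u\in U_1\cap G^\omega$. Their $W_\aff$-translates cover $\mathcal C$.

c) $K$ is dense in $K^\omega$ (by connectedness and the Trotter formula).

We call $ue^x\in X_\tau$, $\tau\ge0$, \emph{tame} if $u$ converges in the open unit disc. Its Gram forms then extend to analytic vectors, so $G^\omega$ acts on tame points. We call $g\in Y$ tame if $u$ and $\tu$ converge in the open unit disc. For tame $g$ and $y$, and $\ep>0$, we put
\begin{equation}\label{product}
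g\cdot e^{\ep d}y=um\,e^{\ep d}\,(e^{-\ep d}\tu^*e^{\ep d})\,y\in X .
\end{equation}
The factor in brackets lies in $G^\omega$. The Gram form of this point is $\|y^*e^{\ep d}g^*w\|^2$.

\begin{Lem}\label{cartan}
If $y$ is tame and $\ep>0$, then $e^{\ep d}y=ke^xK$ with $k\in K^\omega$ and $x$ dominant.
\end{Lem}
\begin{proof}
Let $b=e^{\ep d}y\in B$. By a), $T=bb^*$ is a compact positive operator on the completion of $V_0$, with values in analytic vectors. By b), it preserves $\mathcal C$. For suitable $k\in K$ the normalized vectors $T^nkv_0$ converge to an eigenvector $w$, which is analytic.

Some $K$-translate of $w$ is not orthogonal to $v_0$. By b) and \eqref{J} this translate is a multiple of $uv_0$, where $u\in U_1$ and the $J_\al(u)$ decay exponentially. So $w=\pm kv_0$ with $k\in K^\omega$. All coordinates $J_\al$ of the point $k^{-1}bK$ vanish, so it lies in $G(\RR)AK$. Now use the Cartan decomposition of $G(\RR)$ and the action of $W_\aff$.
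\end{proof}

\subsection{The Hecke algebra}
A function on $X$ has \emph{level} $l\in\RR$ if $f(e^{s\delta}y)=e^{ls}f(y)$. A \emph{measure of level $l$} is a functional on such functions of the form
$$\mu(f)=\int f\,\Phi_{l\omega_0}^{-1}\,d\mu',$$
where $\mu'$ is a finite complex Borel measure on the group $B/e^{\RR\delta}$. We call $\mu$ \emph{normalized} if $\mu'$ is a probability measure. It is $K$-invariant if $\mu(f\circ k)=\mu(f)$ for all $k\in K$, whenever $f$ and $f\circ k$ are both $O(\Phi_{l\omega_0})$. In that case $|\mu|$ is invariant too, so $\mu$ is a combination of positive invariant measures.

Let $\calH_\tau$ be the space of $K$-invariant measures of level $l$ on $X_\tau$, and put $\calH=\bigoplus_{\tau\in\RR}\calH_\tau$. This is an associative algebra under
$$(\mu_1*\mu_2)(f)=\mu_1\bigl(gK\mapsto\mu_2(f\circ g)\bigr),$$
which is the convolution of $\mu_1'$ and $\mu_2'$. We call it the \emph{spherical Hecke algebra}.

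From now on $l>0$ and $\ka=l+h^\vee$. The letter $\Lam$ denotes a complex weight of level $\ka$, and $\lam$ denotes its finite part. We put $\Lam_0=l\omega_0+\rho$. The \emph{Satake transform} is
$$S\mu(\Lam)=\mu(\Phi_{\Lam-\rho}).$$
Let $\calO_a$ be the space of entire $W\ltimes\ka Q^\vee$-invariant functions $\psi$ on $\gra_\CC$ with $|\psi(\lam)|\le Ce^{a|\Im\lam|^2/2\ka}$, and let $\calO=\bigcup_a\calO_a$.

\begin{Lem}\label{basic}
\begin{enumerate}
\item For $\mu\in\calH_\tau$ the integral $S\mu(\Lam)$ converges absolutely and equals $e^{\tau(\Lam,\Lam)/2\ka}\widehat\mu(\lam)$ with $\widehat\mu\in\calO_\tau$. The map $S$ is a homomorphism.
\item $\calH_\tau=0$ for $\tau<0$, and $\calH_0=\CC$.
\item Every $\mu\in\calH_\tau$ is carried by tame points and is $K^\omega$-invariant. The normalized invariant measures with $0\le\tau\le\tau_1$ form a weakly compact set.
\end{enumerate}
\end{Lem}
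\begin{proof}
We may assume that $\mu$ is normalized.

(1) By the theory for $SL_2(\RR)$, the $K_i$-averages of $\Phi_{\Lam-\rho}$ and $\Phi_{s_i\Lam-\rho}$ coincide. So $S\mu$ is finite on $W_\aff\Lam_0$. Modulo $\delta$, the convex hull of this orbit contains every real $\Lam$. Hence $S\mu$ is entire and $W_\aff$-invariant. The bound on $\widehat\mu$ follows from periodicity and $|S\mu(\Lam)|\le S\mu(\Re\Lam)$. Finally, each $\Phi_\nu$ is a character of $B$.

(2) By Liouville's theorem $\calO_\tau=0$ for $\tau<0$ and $\calO_0=\CC$. This settles $\tau<0$. For $\tau=0$ it shows that, for almost every $y$, the finite part of the $A$-component vanishes on $Ky$. The group $K_i$ moves this component only along $\al_i$, so $\|y^*kv_j\|$ is independent of $k$. Differentiating along $q_\al$ gives $\la yy^*v_j,f_\al v_j\ra=0$ for all $\al$ and $j$. This forces the $U$-component of $y$ to be trivial.

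(3) For real $\al$, $t\mapsto k_\al(t)v_0$ is a trigonometric polynomial of degree $O(n_\al)$. Its derivative at $0$ is a combination of $O(n_\al)$ of its values, with coefficients $O(n_\al)$. We have $|J_\al|\le\|y^*f_\al v_0\|/\|y^*v_0\|$ and $\mu(\|y^*kv_0\|^l)=1$. By \S\ref{notation} this gives, for all $\al$,
\begin{equation}\label{moment}
\int|J_\al|^l\,d\mu'\le C(1+n_\al)^C .
\end{equation}
Tameness follows from the Borel-Cantelli lemma. Tightness follows from \S\ref{XY}, since $Kv_0$ spans $V_0$.

Now let either $k\in K^\omega$ be a limit of elements of $K$, or $\mu$ be a limit of invariant measures. Fatou's lemma gives $\mu(f\circ k)\le\mu(f)$ for continuous $f\ge0$. The same inequality for $k^{-1}$ yields equality.
\end{proof}

\subsection{An example}
The following illustration is not used later. Replace $G$ by its maximal torus, and let $K$ be generated by $Q^\vee$ and the $\exp(tq_\al)$ with $\al$ imaginary. Write $u=\exp\sum u_\al f_\al$. On $X_\tau$ the element $\exp(tq_\al)$ shifts $u_\al$ by $-t(1-e^{-2n_\al\tau})$. Invariance at level $l$ makes the $u_\al$ independent Gaussian variables of variance $(1-e^{-2n_\al\tau})/ln_\al$. If the $A$-component runs over one lattice orbit, the Satake transform is a theta function, as in \cite[\S3]{BK}. Note that $\log u$ is almost surely not square integrable on the unit circle. This is why the completion cannot be avoided.

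\section{The main result}\label{results}

\subsection{Orbital measures}
We extend functions on $Y$ to $\RR^\times Y$ by $F(sg)=|s|^lF(g)$. The first theorem supplies the Haar measure of $K$ at level $l$.

\begin{Thm}\label{haarthm}
There is a probability measure $M$ on $Y$ with the following properties. It is carried by tame elements and is invariant under $g\mapsto g^*$. For every $k\in K$ we have $kg\in\RR^\times Y$ almost surely, and $\int F(kg)\,dM=\int F(g)\,dM$ for all Borel $F\ge0$.
\end{Thm}

It follows that $M$ is also invariant on the right. For $x\in\gra_\aff$ of positive level we put
$$\mu_x(f)=\int f(g\cdot e^xK)\,dM(g),\qquad\varphi_\Lam(x)=\mu_x(\Phi_{\Lam-\rho}).$$
The second formula is Harish-Chandra's integral for the spherical function. Let $\calA=\{\xi\in\gra: d+\xi\text{ is dominant}\}$ be the closed alcove. Here is our main result.

\begin{Thm}\label{main}
Let $\tau>0$.
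\begin{enumerate}
\item The map $\nu\mapsto\int_\calA\mu_{\tau(d+\xi)}\,d\nu(\xi)$ is a bijection from the complex Borel measures on $\calA$ onto $\calH_\tau$. It matches the positive measures on the two sides.
\item The Satake transform is injective. In particular, $\calH$ is commutative.
\item The image of $\calH_\tau$ under $\mu\mapsto\widehat\mu$ contains $\calO_a$ for all $a<\tau$. The measures $\gamma_\tau\in\calH_\tau$ with $\widehat\gamma_\tau=1$ are positive and form a semigroup. If $\calH^\circ$ is the ideal they generate, then $S$ induces isomorphisms of graded algebras
$$\calH^\circ\simeq\bigoplus_{\tau>0}e^{\tau(\Lam,\Lam)/2\ka}\bigcup_{a<\tau}\calO_a,\qquad
\calH[\gamma^{-1}]\simeq\bigoplus_{\tau\in\RR}e^{\tau(\Lam,\Lam)/2\ka}\,\calO .$$
\end{enumerate}
\end{Thm}

The inverse of $S$ is given explicitly in Theorem \ref{inv}.

\subsection{Negative levels and Eisenstein series}\label{negative}
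For $\mu\in\calH_\tau$ put $\check\mu(f)=\mu\bigl(b\mapsto f(b^{-1})\Phi_{-2\rho}(b)\bigr)$. This is a measure of level $-l-2h^\vee$ on $X_{-\tau}$, and it is $K$-invariant. Indeed, for $k\in K_i$ write $kb=b_kk'$ with $b_k\in B$ and $k'\in K_i$. Then $b_k^{-1}K=k'b^{-1}K$ and $dk'=\Phi_{-\al_i}(b_k)\,dk$, while $\Phi_{\al_i-2\rho}$ is $K_i$-invariant. The same construction works in the other direction, and $S\check\mu(-\Lam)=S\mu(\Lam)$. So Theorem \ref{main} also describes the Hecke algebra of shifted level $-\ka$.

Garland's Eisenstein series $E_{-\Lam}(y)=\sum_\gamma\Phi_{-\Lam-\rho}(\gamma y)$, where $\gamma$ runs over the integral loop group modulo its Borel subgroup, converges absolutely when $y$ has negative level and $\Re\Lam-\rho$ is strictly dominant \cite{Ga2}. By Fubini's theorem $\check\mu(E_{-\Lam}\circ g)=S\mu(\Lam)E_{-\Lam}(gK)$. Thus it is a Hecke eigenfunction at the real place.

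\section{The Haar measure}\label{haar}

\subsection{Wiener measure}
In this section a loop is a map $k:S^1\to G_c$ with $k(\bar z)=\overline{k(z)}$. Writing $z=e^{i\theta}$, we view it as a path on $[0,\pi]$ with both ends in $K_\fin$. Elements of $K^\omega$ give such loops. We write $\la\,,\ra$ for the pairing of $\operatorname{Lie}G_c$-valued functions on $[0,\pi]$.

Let $\ep=\pi/2N$ with $N\to\infty$. Let $\bw_\ep$ be the law of Brownian motion on $G_c$ run at speed $1/\ep$, started from Haar measure on $K_\fin$ and conditioned to end in $K_\fin$. It is invariant under $k\mapsto k^{-1}$ and is carried by $\frac13$-H\"older loops. Put $\eta'(k)=\ep\,dk\,k^{-1}$. For a smooth loop $k_0$, the Cameron-Martin formula for pinned Brownian motion \cite{MM} gives
\begin{equation}\label{CM}
d\bw_\ep(k_0k)=\exp\bigl(-\la k_0^{-1}\dot k_0,\eta'(k)\ra+O(\ep)\bigr)\,d\bw_\ep(k).
\end{equation}
All terms $O(\ep)$ in this section are bounded uniformly in $k$.

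\subsection{The weight}
For smooth $k$ put $\sigma(k)=|\la kv_0,v_0\ra|$. Let $R=\Ad k$, and let $H$ be the Hankel operator with symbol $R$. The adjoint representation has index $2h^\vee$, so (cf.\ \cite{PS})
$$\sigma(k)^{4h^\vee}=\det(1-H^*H),\qquad \Tr H^*H=\frac1{8\pi^2}\iint\frac{\|R(z)-R(z')\|^2}{|z-z'|^2}\,d\theta\,d\theta'.$$
Split the last integral as $Q^<+Q^>$, according to whether the angle between $z$ and $z'$ is less than $\ep$. Define
$$\Sigma(k)=\Bigl(\det\bigl((1-H^*H)e^{H^*H}\bigr)\,e^{-Q^>(k)}\Bigr)^{l/4h^\vee}\in[0,1].$$
For smooth $k$ this equals $\sigma^l\exp(lQ^</4h^\vee)$. By Peller's theorem \cite{Pe},
\begin{equation}\label{peller}
\Tr(H^*H)^2\le C\iint\frac{\|R(z)-R(z')\|^4}{|z-z'|^2}\,d\theta\,d\theta' .
\end{equation}
So $\Sigma$ extends continuously to $\frac13$-H\"older loops. If $\Sigma(k)>0$, the Toeplitz operator of $R$ is invertible. Then $k$ has a Birkhoff factorization, which defines a point $g(k)\in Y$ depending continuously on $k$. Let $M_\ep=Z_\ep^{-1}\Sigma\,\bw_\ep$, normalized to be a probability measure.

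Expanding $\Ad k_0(z')^{-1}k_0(z)$ to first order in $\theta-\theta'$ gives
$$\frac l{4h^\vee}\bigl(Q^<(k_0k)-Q^<(k)\bigr)=\la k_0^{-1}\dot k_0,\eta''(k)\ra+O(\ep).$$
Here $\eta''(k)(\theta)$ is a fixed multiple of the projection to $\operatorname{ad}(\operatorname{Lie}G_c)$ of
$$\int_{|\theta-\theta'|<\ep}\bigl(R(z)R(z')^{-1}-1\bigr)\frac{(\theta-\theta')\,d\theta'}{|z-z'|^2},$$
which makes sense for H\"older loops. Put $\eta=\eta'-\eta''$. From the definitions,
\begin{equation}\label{cov}
\eta(k_0kk_1)=\Ad(k_0)\eta(k)+O(\ep)
\end{equation}
for smooth $k_0,k_1$. Now let $k_0,k_1\in K$. By \eqref{CM}, \eqref{cov}, inversion symmetry and continuity, on the set $\{\Sigma>0\}$ we have
\begin{equation}\label{RN}
\frac{dM_\ep(k_0kk_1)}{dM_\ep(k)}=|\la k_0g(k)k_1v_0,v_0\ra|^l\,
e^{-\la k_0^{-1}\dot k_0,\eta(k)\ra+\la\dot k_1k_1^{-1},\eta(k^{-1})\ra+O(\ep)} .
\end{equation}
So we must show that $\eta$ tends to $0$. This is delicate, because $M_\ep$ may live on events of exponentially small Wiener measure.

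\begin{Lem}\label{bounded}
Along a subsequence, the finite-dimensional distributions of $\eta$ under $M_\ep$ converge to those of a probability measure $\Pi$ on a ball in $L^2([0,\pi],\operatorname{Lie}G_c)$.
\end{Lem}
\begin{proof}
Cut $[0,\pi]$ into intervals of length $\ep$. Let $X_j$ be the $\frac13$-H\"older seminorm of $k$ on the $j$-th interval, rescaled to unit length. Consider the event that $k$ stays in a small fixed neighbourhood of $1$ and all $X_j$ are bounded by a large constant. By the Markov property it has $\bw_\ep$-probability at least $e^{-C/\ep}$. On it $\|H\|\le\frac12$, while $Q^>$ and the integral in \eqref{peller} are $O(1/\ep)$. Hence $Z_\ep\ge e^{-C/\ep}$, and so $M_\ep\le e^{C/\ep}\bw_\ep$.

On each half of $[0,\pi]$, read from its outer end, $\bw_\ep$ has uniformly bounded density with respect to free Brownian motion. For the latter the $X_j$ are independent with Gaussian tails, and $\eta'$ is a white noise of variance $\ep$. Moreover $\|\eta''\|^2\le C\ep\sum X_j^2$. So for smooth orthonormal $b_1,\dots,b_m$ the Cauchy-Schwarz inequality gives
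$$\int\exp\Bigl(\frac c\ep\sum_j\la\eta,b_j\ra^2\Bigr)dM_\ep\le C_me^{C/\ep},$$
with $c,C>0$ independent of $m$. Thus $\sum_j\la\eta,b_j\ra^2\le C/c+1$ with probability tending to $1$. A diagonal argument finishes the proof.
\end{proof}

\begin{Prop}\label{MW}
The measure $\Pi$ is concentrated at $0$.
\end{Prop}
\begin{proof}
We show that $\eta$ can be rotated on an arbitrarily short arc at bounded cost. This is incompatible with the Lebesgue differentiation theorem unless $\eta=0$.

Let $(e,h,f)$ be a $K_\fin$-conjugate of the $\mathfrak{sl}_2$-triple of a long root. For $a$ in the upper half of the unit disc put
$$b(z)=\frac{(z-a)(z-\bar a)}{(1-\bar az)(1-az)},\qquad k_t=\exp t(eb-fb^{-1})\in K^\omega .$$
We have $|\dot k_t|\le CP_a$ on $[0,\pi]$, where $P_a$ is the Poisson kernel. The element $fb^{-1}$ kills $v_0$, and $[fb^{-1},eb]v_0=2v_0$. So $v_0$ generates a three-dimensional representation, and $\la k_tkv_0,v_0\ra$ is a combination of $1$, $\cos2t$ and $\sin2t$. Therefore
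$$\sigma(k)\le\sum_t\sigma(k_tk),\qquad t\in\{\pi/4,\ \pi/2,\ 3\pi/4\}.$$
By \eqref{CM} and continuity it follows that
$$dM_\ep(k)\le C\sum_te^{\la k_t^{-1}\dot k_t,\eta(k)\ra+O(\ep)}\,dM_\ep(k_tk),$$
where $C$ depends only on $l$. Fix $a$, let $\ep\to0$ and use \eqref{cov}. For any Borel set $E$ on which $\int|\eta|P_a\,d\theta\le C_1$ we obtain
\begin{equation}\label{contig}
\Pi(E)\le C_2\sum_t\Pi(\Ad(k_t)E),
\end{equation}
with $C_2$ depending on $C_1$ but not on $a$.

Suppose that the proposition fails. By Fubini's theorem there is $\theta_0\in(0,\pi)$ which is almost surely a Lebesgue point of $\eta$, and such that the support of the law of $\eta(\theta_0)$ contains some $\eta_0\ne0$. The $K_\fin$-conjugates of $h$ generate $\grg$, so we can choose the triple with $[h,\eta_0]\ne0$.

Regard $k_t$ as a function of $b\in S^1$. Its logarithmic derivative has mean $\frac i2(\cos2t-1)h$. Hence $\Ad(k_t)\eta_0$ is a non-constant function of $b$ for each of our three values of $t$. Let $a$ tend radially to $e^{i\theta_0}$. Then $b$ becomes uniformly distributed under $P_a\,d\theta$. Put
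$$E_a=\Bigl\{\eta:\int|\eta-\eta_0|P_a\,d\theta<c\Bigr\},\qquad \operatorname{osc}_a\eta=\inf_{\eta_1\in\operatorname{Lie}G_c}\int|\eta-\eta_1|P_a\,d\theta .$$
If $c>0$ is small enough, then $\operatorname{osc}_a>c$ on $\Ad(k_t)E_a$ for $a$ near $e^{i\theta_0}$. Since $\theta_0$ is a Lebesgue point, $\Pi(\operatorname{osc}_a>c)\to0$ and $\liminf\Pi(E_a)>0$. This contradicts \eqref{contig}.
\end{proof}

\subsection{Proof of Theorem \ref{haarthm}}
By Proposition \ref{MW} the exponential in \eqref{RN} tends to $1$ in probability. The left hand side of \eqref{RN} has integral at most $1$. So every matrix coefficient of $g(k)$ in $V_0$ is tight. By \S\ref{XY} the laws of $g(k)$ have a limit point $M$, which is $*$-invariant. Fatou's lemma gives $\int F(kg)\,dM\le\int F\,dM$ for $k\in K$ and $F\ge0$, where $F$ is extended by zero outside $\RR^\times Y$. Applying this also to $k^{-1}$, we get equality when $F$ is supported in $k\RR^\times Y$.

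It remains to see that $Z=\{g:kg\notin\RR^\times Y\}$ is a null set. We may assume that $k\in K_i$. Each $K_i$-orbit meets $\RR^\times Z$ in a finite set. By Fubini's theorem and the equality just proved, $Z\cap k_{\al_i}(t)\RR^\times Y$ is null for almost all $t$. Letting $t\to0$ gives $M(Z)=0$.

Finally, the proof of \eqref{moment} applies to $J_\al(u)$ and $J_\al(\tu)$ under $M$. Hence $M$ is carried by tame elements.\qed

\section{Orbital measures and spherical functions}\label{orbital}

\subsection{Two identities}
Let $k\in K^\omega$ and $w_i=\pm kv_i$. We take means and variances of operators in the state $w_i$. Let $s^i_\al$ be the mean of $p_\al$, and let $m_i\in\gra_\aff$ represent the mean on $\gra_\aff$. Let $h_1,\dots,h_r$ be an orthonormal basis of $\gra$. Then
\begin{gather}
(m_i,m_j)+\tfrac12\sum_\al s_\al^is_\al^j=(\omega_i,\omega_j),\label{I1}\\
\sum_\al\bigl(\Var_ip_\al-(m_i,\al)\bigr)+2\sum_j\Var_ih_j=2(\rho,\omega_i-m_i).\label{I2}
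\end{gather}
The first identity says that $\Ad k$ preserves the invariant form.

For the second, let $\square=2d\delta+\sum h_j^2$. The Casimir operator $\square+2\rho+2\sum f_\al e_\al$ acts on $V_i$ by $(\omega_i+2\rho,\omega_i)$. The expression $\square+\sum(e_\al^2+f_\al^2)$ is the Casimir tensor with $*$ applied to one factor. It defines a $K^\omega$-invariant quadratic form on analytic vectors, so its mean is $(\omega_i,\omega_i)$. Add these two relations, and use $p_\al^2=e_\al^2+f_\al^2+2f_\al e_\al+\al$ together with \eqref{I1}.

Now let $i=0$, and let $E$ be the mean of $L$. Then $m_0=d+\bar m-E\delta$ with $\bar m\in\gra$, and \eqref{I1} reads
\begin{equation}\label{energy}
|\bar m|^2+\tfrac12\sum s_\al^2=2E .
\end{equation}
The left hand side is the mean square of $|\dot k|$ on the circle. If $F=\sum F_nz^n$ is the loop $\Ad(k^{-1})p_\al$, then $\Var p_\al=\sum_{n>0}n|F_n|^2\le\|F\|\,\|\dot F\|$. The same applies to $h_j$. Therefore
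\begin{equation}\label{var}
\Var_0p_\al\le C(n_\al+\sqrt E),\qquad\Var_0h_j\le C\sqrt E .
\end{equation}

We apply all this to the vectors $w_i=e^xg^*v_i/N_i$, where $N_i=\|e^xg^*v_i\|$, $g$ is tame and $x$ has positive level. Let $q_\al$ act on the vectors $g^*v_i$. We have $\Ad(e^x)q_\al=\sinh(\al,x)p_\al+\cosh(\al,x)q_\al$ and $[p_\al,q_\al]=-2\al$. Hence
\begin{equation}\label{rules}
\begin{gathered}
q_\al\log N_i=\sinh(\al,x)s_\al^i,\\
q_\al s^i_\al=2\sinh(\al,x)\Var_ip_\al-2\cosh(\al,x)(m_i,\al).
\end{gathered}
\end{equation}
By Theorem \ref{haarthm} and \S\ref{notation}, $\int q_\al F\,dM=0$ for any function $F$ of level $l$ which is smooth along the circle subgroups of $K$ and integrable together with its derivatives along them.

\begin{Prop}\label{finite}
If $x$ has level $\tau>0$, then $\mu_x$ has finite mass. Hence $\mu_x\in\calH_\tau$.
\end{Prop}
\begin{proof}
Since $e^{x-\tau d/2}$ is bounded, it suffices to treat $x=\tau d$ for all $\tau>0$. We drop the index $i=0$. We have $g^*v_0=\tu v_0$, and we must show that $\int N^l\,dM<\infty$.

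Let $\sigma=|\la g^*v_0,v_0\ra|$. On $Y$ we have $\sigma=1$ and $q_\al\log\sigma=J_\al:=J_\al(\tu)$. Let $\vartheta(t)=t^l\chi(t/T)$, where $\chi$ is a smooth decreasing cutoff function; thus $t\vartheta'\le l\vartheta$. Put
$$F_\al=\sigma^l\,\vartheta(N/\sigma)\,e^{-n_\al\tau}s_\al .$$

We first check integrability. On the support of $\vartheta(N)$ we have $e^{-n_\al\tau}|J_\al|\le C_T\sqrt{n_\al}$. Together with \eqref{moment}, this shows that each sum $\sum n_\al^ke^{-n_\al\tau}|J_\al|$ has moments of all orders on that set. By \eqref{J},
\begin{equation}\label{Lw}
Lw=\sum e^{-n_\al\tau}J_\al f_\al w .
\end{equation}
By \S\ref{analytic}a) and interpolation, $\|L^kw\|$ is bounded by a polynomial in these sums. The quantities $s_\al$ and $\Var p_\al-(m,\al)$ are controlled by $e_\al w$. So they decay faster than any power of $n_\al$, with constants polynomial in the norms $\|L^kw\|$. Thus the integration by parts is legitimate, and $\sum q_\al F_\al$ converges in $L^1(M)$.

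By \eqref{Lw} we have $\sum e^{-n_\al\tau}J_\al s_\al=2E$. Now \eqref{rules} gives
$$\sum q_\al F_\al=(l\vartheta-N\vartheta')(2E-P)+l\vartheta P+\vartheta P',$$
where
\begin{gather*}
P=\tfrac12\sum(1-e^{-2n_\al\tau})s_\al^2,\\
P'=\sum\bigl(\Var p_\al-(m,\al)\bigr)-\sum e^{-2n_\al\tau}\bigl(\Var p_\al+(m,\al)\bigr).
\end{gather*}
By \eqref{energy}, $0\le P\le2E$. By \eqref{I2} and \eqref{var}, $P'\ge2h^\vee E-C(1+\sqrt E)\ge h^\vee E-C'$, with $C'$ independent of $T$. Hence
$$\int\vartheta(N)\,(h^\vee E-C')\,dM\le0 .$$
Letting $T\to\infty$, we get $\int N^l\,dM\le C\int_{E\le E_0}N^l\,dM$ for some constant $E_0$. If $E\le E_0$, then $N$ is at most twice the norm of the part of $g^*v_0$ of energy at most $2E_0$. That norm lies in $L^l(M)$, because $Kv_0$ spans $V_0$.
\end{proof}

We regard $\square$ as a differential operator on $\gra_\aff$. On the open dominant chamber put
$$D(x)=e^{(\rho,x)}\prod_\al\bigl(1-e^{-2(\al,x)}\bigr)^{1/2},\qquad V(x)=\frac14\sum_\al\frac{(\al,\al)}{\sinh^2(\al,x)} .$$
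The next equation is the non-stationary elliptic Calogero-Moser equation with coupling constant $\frac12$.

\begin{Prop}\label{pde}
The function $\varphi_\Lam$ is smooth and $W_\aff$-invariant on $\{\tau>0\}$, and
$(\square+V)(D\varphi_\Lam)=(\Lam,\Lam)D\varphi_\Lam$.
\end{Prop}
\begin{proof}
Adding a multiple of $\delta$ to $\Lam$ does not affect the claim. So let $\nu=\Lam-\rho=\sum l_i\omega_i$. Then $\varphi_\Lam=\int F\,dM$ with $F=\prod N_i^{l_i}$. This converges by Proposition \ref{finite} and Lemma \ref{basic}, and it is $W_\aff$-invariant because $M$ is right invariant.

Let $a_i$ be the level of $\omega_i$. By Jensen's inequality, $\|L^kw_i\|$ is bounded by a polynomial in $\log(N_i(x-\ep d)/N_i(x))$. Moreover
$$|F|^2\Bigl(\frac{N_i(x-\ep d)}{N_i(x)}\Bigr)^{l/a_i}=\Phi_{2\Re\nu-l\omega_i/a_i}(g\cdot e^xK)\;\Phi_{l\omega_i/a_i}(g\cdot e^{x-\ep d}K),$$
and both factors have level $l$. So $F$ times any polynomial in the $\|L^kw_i\|$ is integrable, locally uniformly in $x$. This gives smoothness and justifies the computation below.

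Put $s_\al=\sum l_is_\al^i$, $m=\sum l_im_i$ and $\Var=\sum l_i\Var_i$. Then $\partial_\al F=(m,\al)F$ and $\square F=\bigl((m,m)+2\sum\Var h_j\bigr)F$. By \eqref{rules}, the relation $\int q_\al(Fs_\al)\,dM=0$ reads
$$\int F\,\bigl(s_\al^2+2\Var p_\al-2(m,\al)\bigr)\,dM=2\bigl(\coth(\al,x)-1\bigr)\partial_\al\varphi_\Lam .$$
Summing over $\al$ and using \eqref{I1} and \eqref{I2}, we get
$$\square\varphi_\Lam+2(\nabla\log D,\nabla\varphi_\Lam)=\bigl((\Lam,\Lam)-(\rho,\rho)\bigr)\varphi_\Lam .$$
The denominator identity gives $\square D^2=4(\rho,\rho)D^2$, and a direct computation gives $\square\log D=-2V$. Hence $\square D=((\rho,\rho)-V)D$, and the proposition follows.
\end{proof}

\begin{Prop}\label{mixture}
Let $\tau>0$. Every positive $\mu\in\calH_\tau$ equals $\int\mu_{\tau(d+\xi)}\,d\nu(\xi)$ for some finite positive measure $\nu$ on $\calA$.
\end{Prop}
\begin{proof}
Assume that $\mu$ is normalized. The integral $\int f(g\cdot ke^xK)\,dM$ does not depend on $k\in K$. By the Fatou argument of Lemma \ref{basic}(3), it does not depend on $k\in K^\omega$ either.

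In \eqref{product} write the bracket as $b'k$ with $b'\in B$ and $k\in K^\omega$. Then $g\cdot e^{\ep d}y=b_g\,ky$, where $b_g\in B$ represents $g\cdot e^{\ep d}K$. Since $\mu$ is $K^\omega$-invariant, for $f\ge0$ we obtain
$$(\mu_{\ep d}*\mu)(f)=\mu\Bigl(y\mapsto\int f(g\cdot e^{\ep d}y)\,dM\Bigr)=\mu\bigl(y\mapsto\mu_{x(y)}(f)\bigr).$$
Here $x(y)$ is given by Lemma \ref{cartan}. It is measurable, since $e^{(\omega_i,x(y))}$ is the operator norm of $e^{\ep d}y$ on $V_i$.

Thus the normalization of $\mu_{\ep d}*\mu$ is an average of normalized orbital measures of degree $\tau+\ep$. These depend continuously on $x$, by dominated convergence, and $\calA$ is compact. By Lemma \ref{basic}(2),(3), the normalization of $\mu_{\ep d}$ tends to the unit as $\ep\to0$. The proposition follows on passing to the limit.
\end{proof}

\section{The radial heat equation and proof of Theorem \ref{main}(1),(2)}\label{heat}

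\subsection{The equation on the alcove}\label{alcove}
From now on we normalize $\Lam$ by $(\Lam,\Lam)=0$, so that $S\mu(\Lam)=\widehat\mu(\lam)$. Put $x=\tau(d+\xi)$ and
$$f_\lam(\tau,\xi)=\tau^{r/2}e^{-\ka\tau|\xi|^2/2}D(x)\varphi_\Lam(x),\qquad\calL_\tau=-\Delta_\xi-\tau^2V(x).$$
Proposition \ref{pde} becomes $2\ka\tau^2\partial_\tau f_\lam=\calL_\tau f_\lam$.

Let $j(\xi)=\prod_{\al\in\Delta_+}\sin\pi(\al,\xi)$. Call a function on $\calA$ \emph{admissible} if it is $j^{1/2}$ times a smooth $W_\aff$-invariant function. The $f_\lam$ are admissible. Recall that $\calA$ is the space of $K_\fin$-orbits on the compact symmetric space $G_c/K_\fin$, with radial density $j$, and that smooth invariant functions on the two spaces correspond (cf.\ \cite{He,Da}). The function $\sum_n\tau^2\sinh^{-2}\tau(t+n)-\pi^2\sin^{-2}\pi t$ is smooth. Therefore $j^{-1/2}\calL_\tau j^{1/2}$ is minus the Laplacian of $G_c/K_\fin$ plus a smooth potential. So the adjoint equation
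\begin{equation}\label{adj}
2\ka\tau^2\partial_\tau p=-\calL_\tau p
\end{equation}
is an ordinary heat equation on a compact manifold.

For an admissible solution $p$ put $d\nu_\tau=\tau^{r/2}e^{-\ka\tau|\xi|^2/2}D\,p\,d\xi$. The measure $\mu=\int\mu_{\tau(d+\xi)}\,d\nu_\tau$ has the transform
\begin{equation}\label{pairing}
\widehat\mu(\lam)=\int_\calA f_\lam\,p\,d\xi ,
\end{equation}
which does not depend on $\tau$. Conversely, given a measure $\nu$ on $\calA$ and $\tau_0>0$, there is an admissible solution on $\tau>\tau_0$ with $\nu_\tau\to\nu$ as $\tau\to\tau_0$. It is positive if $\nu$ is, and \eqref{pairing} is then also the transform of $\int\mu_{\tau_0(d+\xi)}\,d\nu$.

We shall prove that $p$ cannot die out as $\tau\to\infty$. What matters in the next lemma is that $\frac23<1$.

\begin{Lem}\label{hardy}
Let $\tau_1>0$. There is $C$ such that $0\le\tau\partial_\tau\calL_\tau\le\frac23(\calL_\tau+C)$ for $\tau\ge\tau_1$, as quadratic forms on admissible functions.
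\end{Lem}
\begin{proof}
Write $t_\al=(\al,x)$ and $w=\prod\tanh^{1/2}(t_\al/2)$, the product being over real roots. If $p$ is admissible, then $p/w$ is smooth on $\calA$, and
$$\int \bar p\,\Bigl(-\Delta+\frac{\Delta w}w\Bigr)p=\int w^2\,|\nabla(p/w)|^2\ge0 .$$
Let $F(t)=1/\sinh\tau t$ and $P(t)=\sum_{n\in\ZZ}F(t+n)$. Then $\nabla\log w=\frac\tau2\sum_{\al\in\Delta_+}\al P_\al$, where $P_\al=P((\al,\xi))$. We claim that
\begin{equation}\label{cross}
|\nabla\log w|^2\le\tau^2V+C .
\end{equation}

For $0<t\le\frac12$ the difference $P(t)-F(t)$ is negative and is $O(e^{-\tau/2})$. Hence $P(t)^2\le F(t)^2+Ce^{-\tau}$. Since $P(1-t)=-P(t)$, this takes care of the diagonal terms in \eqref{cross}.

For the other terms let $N_{\al,\beta}$ be the structure constants of a Weyl basis of $\grg$. They satisfy $(\al,\beta)=N_{\al,-\beta}^2-N_{\al,\beta}^2$ and $N_{\al+\beta,-\al}^2=N_{\al,\beta}^2$. Summing over unordered pairs of distinct roots in $\Delta_+$, we get
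$$\sum(\al,\beta)P_\al P_\beta=-\sum_{\al+\beta\in\Delta_+}N_{\al,\beta}^2\bigl(P_\al P_\beta-P_{\al+\beta}(P_\al+P_\beta)\bigr).$$
Each bracket on the right is a sum of terms
$$F(a)F(b)+F(b)F(c)+F(c)F(a)=\Bigl(2\cosh\frac{\tau a}2\cosh\frac{\tau b}2\cosh\frac{\tau c}2\Bigr)^{-1}$$
with $a+b+c=0$, so it is positive. This proves \eqref{cross}.

We have $\Delta\log w=-\frac{\tau^2}2\sum(\al,\al)\cosh t_\al/\sinh^2t_\al$. Therefore
\begin{align*}
\calL_\tau+C&\ge\frac{\tau^2}2\sum(\al,\al)\frac{\cosh t_\al-1}{\sinh^2t_\al},\\
\tau\partial_\tau\calL_\tau&=\frac{\tau^2}2\sum(\al,\al)\frac{t_\al\coth t_\al-1}{\sinh^2t_\al}.
\end{align*}
It remains to note that $0\le t\coth t-1\le t^2/3\le\frac23(\cosh t-1)$.
\end{proof}

\begin{Prop}\label{limit}
Let $p$ be a non-zero admissible solution of \eqref{adj}. As $\tau\to\infty$, it converges in $L^2(\calA)$ to a non-zero function $p_\infty$, which is real analytic in the interior of $\calA$.
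\end{Prop}
\begin{proof}
Multiplying $p$ by $e^{C/2\ka\tau}$ replaces $\calL_\tau$ by $\calL=\calL_\tau+C\ge0$. Put $n(\tau)=\la\calL p,p\ra/\|p\|^2$. As long as $p\ne0$, Lemma \ref{hardy} gives
$$n'=\frac{\la(\partial_\tau\calL)p,p\ra}{\|p\|^2}-\frac{\|(\calL-n)p\|^2}{\ka\tau^2\|p\|^2}\le\frac{2n}{3\tau}.$$
So $n=O(\tau^{2/3})$. Then $\partial_\tau\log\|p\|=-n/2\ka\tau^2$ is integrable, and $\|p\|$ decreases to a positive limit. Next,
$$\partial_\tau\la\calL p,p\ra=\la(\partial_\tau\calL)p,p\ra-\|\calL p\|^2/\ka\tau^2$$
gives $\int_T^{2T}\|\calL p\|^2\tau^{-2}d\tau=O(T^{2/3})$. By the Cauchy-Schwarz inequality $\int_T^{2T}\|\partial_\tau p\|\,d\tau=O(T^{-1/6})$. Summing over dyadic $T$ shows that $p$ converges in $L^2$.

We return to the original $p$. Let $\chi$ be a cutoff function supported in the interior of $\calA$ and equal to $1$ near $\xi_0$. Put
$$G_\lam(\tau,\xi)=\tau^{r/2}e^{-\ka\tau(\xi-\lam/\ka)^2/2},$$
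so that $2\ka\tau^2\partial_\tau G_\lam=-\Delta G_\lam$. Then
$$2\ka\tau^2\partial_\tau\int\chi pG_\lam=\int p\,\bigl(2\nabla\chi\cdot\nabla G_\lam+G_\lam\Delta\chi+\tau^2V\chi G_\lam\bigr).$$
This is exponentially small in $\tau$, uniformly for $\lam/\ka$ in a small complex ball around $\xi_0$. So $\lim\int\chi pG_\lam$ is holomorphic in $\lam$. For almost all real $\lam$ in that ball it equals $(2\pi/\ka)^{r/2}p_\infty(\lam/\ka)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1),(2)}
Let $\mathcal R$ be the set of real $\lam$ for which all $l_i=(\Lam-\rho,\al_i^\vee)$ are positive. Since $l>0$, it is a non-empty open subset of $\ka\calA$. For $\lam\in\mathcal R$ we have
$$e^{-(\Lam-\rho,x)}\varphi_\Lam(x)=\int\prod_i\|e^{x-(\omega_i,x)}g^*v_i\|^{l_i}\,dM .$$
For $\tau\ge1$ and $\xi\in\calA$ the integrand is at most $C\prod\|e^{d/2}g^*v_i\|^{l_i}$, which is integrable. Hence $0\le f_\lam\le CG_\lam$. Moreover, in the interior of $\calA$ the ratio $f_\lam/G_\lam$ tends locally uniformly to
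\begin{equation}\label{cdef}
c(\lam)=\int\prod_i|\la gv_i,v_i\ra|^{l_i}\,dM .
\end{equation}
This number is positive, because $M$ is $K_\fin$-invariant. Formula \eqref{cdef} defines a holomorphic function on $\mathcal R+i\gra$, continuous on the closure.

The integral operators with kernels $f_\lam(\tau,\xi)$ are thus uniformly bounded from $L^2(\calA)$ to $L^2(\mathcal R)$, and they converge strongly. Letting $\tau\to\infty$ in \eqref{pairing} gives
\begin{equation}\label{scatter}
\widehat\mu(\lam)=(2\pi/\ka)^{r/2}\,c(\lam)\,p_\infty(\lam/\ka),\qquad\lam\in\mathcal R .
\end{equation}

Now let $\mu=\int\mu_{\tau_0(d+\xi)}\,d\nu$ and suppose that $\widehat\mu=0$. Let $p$ be the solution with initial value $\nu$. Then $p_\infty$ vanishes on an open set. By Proposition \ref{limit} we have $p=0$, and so $\nu=0$. Together with Proposition \ref{mixture} this proves (1) and (2).\qed

\section{The inversion formula and proof of Theorem \ref{main}(3)}\label{inversion}

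\subsection{Harish-Chandra series}\label{series}
Let $\Re\lam\in\ka\calA$. We solve $(\square+V)\Psi_\Lam=0$ by a series
$$\Psi_\Lam(x)=e^{-(\Lam,x)}\sum_\beta b_\beta e^{-2(\beta,x)},\qquad b_0=1,$$
where $\beta$ runs over the non-negative integral combinations of simple roots. The equation means that
$$4(\Lam+\beta,\beta)\,b_\beta=-\sum_\al\sum_{m\ge1}m(\al,\al)\,b_{\beta-m\al}.$$
Write $\beta=\bar\beta+n\delta$. Then $\Re(\Lam+\beta,\beta)\ge|\bar\beta|^2+\max(0,\ka n-C|\bar\beta|)$, which is at least a constant times the height of $\beta$. Induction on the height gives Gangolli's estimate $|b_\beta|\le C_xe^{2(\beta,x)}$, for each strictly dominant $x$ and uniformly in $\lam$. So the series converges absolutely on the tube over the open chamber, uniformly in $\lam$.

Put $c_1(s)=\Gamma(s/2)/\Gamma((s+1)/2)$, which is a multiple of $\int_{-\pi/2}^{\pi/2}\cos^{s-1}t\,dt$. Define
$$\tilde c(\lam)=\lim_{N\to\infty}\prod_{\al\text{ real},\ n_\al\le N}\frac{c_1((\Lam,\al^\vee))}{c_1((\Lam_0,\al^\vee))}.$$
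The limit exists by Stirling's formula, since the first order terms for the roots $\pm\bar\al+n\delta$ cancel. The same formula shows that $\tilde c(\lam)/c_1((\Lam,\al_i^\vee))$ is $s_i$-invariant. For $s>0$, the product formula for $\Gamma$ gives $|c_1(s)/c_1(s+it)|^2\le1+t^2/s^2$. Hence $1/\tilde c$ is holomorphic near $\ka\calA+i\gra$ and is $O(e^{C|\Im\lam|})$ there.

Let $\psi\in\calO_a$ with $a\ge0$, and let $\lam_1\in\ka\calA$. For $x$ in the open chamber, of level $\tau>a$, put
$$I\psi(x)=(2\pi)^{-r}\int_{\gra}\frac{\psi(\lam)}{\tilde c(\lam)}\,\Psi_\Lam(x)\,d\eta,\qquad\lam=\lam_1+i\eta .$$
The factor $e^{-(\Lam,x)}$ decays like $e^{-\tau|\eta|^2/2\ka}$. So the integral converges, and it is independent of $\lam_1$.

\begin{Thm}\label{inv}
\begin{enumerate}
\item (Gindikin-Karpelevich formula) $c=\tilde c$.
\item Let $\psi\in\calO_a$ and $\tau>a\ge0$. Then the measure
$$\mu=\int_{\tau\calA}\mu_x\,D(x)\,I\psi(x)\,dh,\qquad x=\tau d+h,$$
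lies in $\calH_\tau$, and $\widehat\mu=\psi$.
\end{enumerate}
\end{Thm}

The proof needs two lemmas.

\begin{Lem}\label{walls}
The function $I\psi/D$ extends to a real analytic $W_\aff$-invariant function on $\{\tau>a\}$.
\end{Lem}
\begin{proof}
Fix $i$. Put $t=(\al_i,x)$ and $\zeta=(\Lam,\al_i^\vee)/2$, and let $x^\perp$ be the projection of $x$ to the wall $t=0$. Take $\lam_1$ on the corresponding wall of $\ka\calA$, so that $\zeta$ is imaginary. Let $P_\pm$ be the solutions of
$$P''+\coth t\,P'=bP,\qquad b=\zeta^2-\tfrac14,$$
with $\sqrt{\sinh t}\,P_\pm=e^{\mp\zeta t}(1+O(e^{-2t}))$. The classical connection formula is
\begin{equation}\label{legendre}
\frac{P_+}{c_1(2\zeta)}+\frac{P_-}{c_1(-2\zeta)}=\mathrm{const}\cdot\zeta\tan(\pi\zeta)\,P_{\zeta-1/2}(\cosh t).
\end{equation}
The Legendre function on the right is even and holomorphic for $|\Im t|<\pi$, and it grows at most exponentially in $\zeta$.

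We claim that for generic $\lam$ there are formal series $F_0,F_1$ in the $e^{-2\beta}$, respectively even and odd under $s_i$, such that
\begin{equation}\label{ansatz}
\begin{aligned}
\Psi_\Lam&=e^{-(\Lam,x^\perp)}\sqrt{\sinh t}\,(F_0P_++F_1P_+'),\\
\Psi_{s_i\Lam}&=e^{-(\Lam,x^\perp)}\sqrt{\sinh t}\,(F_0P_-+F_1P_-').
\end{aligned}
\end{equation}
Grade the series by the class of $\beta$ modulo $\al_i$, and require each graded piece to be a Laurent polynomial in $e^t$. On expressions $F_0P+F_1P'$ the operator $\partial_t^2+\coth t\,\partial_t$ acts by
$$(F_0,F_1)\mapsto\bigl(F_0''+\coth t\,F_0'+bF_0+2bF_1',\ \ 2F_0'+F_1''-(\coth t\,F_1)'+bF_1\bigr).$$
An odd $F_1$ is divisible by $\sinh t$. So this operator preserves our pairs and their filtration by degree in $e^t$. In degree $j$ its eigenvalues are $(\zeta\pm j)^2-\frac14$.

It follows that the part of $\square+V$ which preserves the grading has eigenvalues $4(\Lam+\beta,\beta)$, with $\beta$ in the given class. For generic $\lam$ it is invertible on every non-zero class. The rest of $V$ is $s_i$-invariant and raises the grading. So we can solve recursively, starting from $(F_0,F_1)=(1,0)$. The uniqueness of formal solutions gives \eqref{ansatz}.

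Now solve \eqref{ansatz} for $F_0$ and $F_1$ by Cramer's rule; the Wronskian is $2\zeta$. By \S\ref{series}, the series $\zeta F_0$ and $\zeta F_1$ converge absolutely on the open chamber, with bounds $O(1+|\zeta|)$. By their symmetry the same is true on the reflected chamber, and hence on the convex hull of the two.

Symmetrize the integrand of $I\psi$ under $s_i$, and apply \eqref{ansatz} and \eqref{legendre}. We find that $I\psi/\sqrt{\sinh t}$ extends holomorphically and $s_i$-invariantly to the part $|\Im t|<\pi$ of the tube over this convex hull. So does $I\psi/D$.

Thus, near any real point with $\tau>a$, the function $I\psi/D$ extends to an invariant holomorphic function on the set where $\Re x$ avoids the faces of codimension at least $2$. By the local form of Bochner's tube theorem \cite[Lemma 2.5.11]{Ho}, a function holomorphic over two sides of a small real triangle, for imaginary parts in a fixed ball, extends to a neighbourhood of its interior. Any point of those faces lies inside such a triangle with two sides avoiding them. So the function extends across them.
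\end{proof}

\begin{Lem}\label{peel}
Let $\lam_0$ be the finite part of $\Lam_0$. Then $|c(\lam_0+i\eta)|\le|\tilde c(\lam_0+i\eta)|$ for $\eta\in\gra$.
\end{Lem}
\begin{proof}
We work modulo the center. Almost every $g$ has a Gauss decomposition $g=ua\tu^*$, with $u,\tu\in U$ and $a$ in the torus. We have $c(\lam_0+i\eta)=\int e^{i(\eta,\log|a|)}\,dM$.

Take a reduced word in $W_\aff$, with initial segments $w_j$ and inversion roots $\beta_1,\dots,\beta_n$. Put $U^j=U\cap w_jUw_j^{-1}$ and $Y^j=\{g:u\in U^j\}$. The root $\beta=\beta_{j+1}$ is simple for $w_jUw_j^{-1}$, so $K_\beta$ acts birationally on $Y^j$. A computation in $SL_2$ shows that $(t,g)\mapsto k_\beta(t)g$ is a bijection from $(-\frac\pi2,\frac\pi2)\times Y^{j+1}$ onto $Y^j$. It multiplies $a$ by $(\cos t)^{\beta^\vee}$. It multiplies $\tu$ on the right by an element of the group attached to $f_{\beta_1},\dots,f_{\beta_{j+1}}$.

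We claim that in the resulting coordinates
\begin{equation}\label{prod}
M=\bigotimes_{m=1}^j\bigl(\cos t_m\bigr)^{(\Lam_0,\beta_m^\vee)-1}dt_m\otimes M^j
\end{equation}
for some measure $M^j$ on $Y^j$. Assume this for $j$. Let $k\in K_\beta$, and suppose that at the point $g\in Y^j$ it multiplies $a$ by $s^{\beta^\vee}$.

Up to signs and unipotent transformations, the coordinates $t_1,\dots,t_j$ identify the normal space of $Y^j$ with $\operatorname{Lie}U/\operatorname{Lie}U^j$. Since $\beta_1+\dots+\beta_j=\rho-w_j\rho$, the Jacobian of $k$ in the normal directions is
$$|s|^{-(\beta_1+\dots+\beta_j,\beta^\vee)}=|s|^{1-(\rho,\beta^\vee)}.$$
By Theorem \ref{haarthm}, $k$ multiplies $M$ by $|s|^{l(\omega_0,\beta^\vee)}$. Apply this to the neighbourhoods $\{|t_m|<\ep\}$ of $Y^j$ and let $\ep\to0$. We find that $k$ multiplies $M^j$ by $|s|^{(\Lam_0,\beta^\vee)-1}$. The element $k=k_\beta(t')$ sends $t=t_{j+1}$ to $t+t'$, with $s=\cos(t+t')/\cos t$. So $(\cos t)^{1-(\Lam_0,\beta^\vee)}M^j$ is invariant under translations in $t$. This is \eqref{prod} for $j+1$.

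Now take a second reduced word, whose inversion roots differ from all the $\beta_m$, and let its root subgroups act on the right. They multiply $u$ on the right by elements of $U^n$. So they preserve $Y^n$, with normal Jacobian $1$, and the same induction continues.

Hence $\log|a|$ is a sum of independent random variables, among them one term $\beta^\vee\log\cos t$ for each inversion root $\beta$ of either word. The characteristic function of this term is the factor of $\tilde c(\lam_0+i\eta)$ indexed by $\beta$. Finally, take the two words to represent the translations by $N\varpi$ and $-N\varpi$, with $\varpi\in Q^\vee$ regular. Their inversion sets are disjoint, and they exhaust the positive real roots as $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{inv}}
By Lemma \ref{walls}, the function
$$p(\tau,\xi)=\tau^{r/2}e^{\ka\tau|\xi|^2/2}\,I\psi(\tau(d+\xi))$$
is an admissible solution of \eqref{adj} for $\tau>a$. The measure attached to it in \S\ref{alcove} is $\mu$. For $\xi$ in the interior of $\calA$ take $\lam_1=\ka\xi$. Then
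$$p(\tau,\xi)=(2\pi)^{-r}\tau^{r/2}\int_\gra\frac{\psi}{\tilde c}(\ka\xi+i\eta)\,e^{-\tau|\eta|^2/2\ka}\,(1+o(1))\,d\eta ,$$
with $o(1)$ uniform in $\eta$. So $p_\infty(\xi)=(\ka/2\pi)^{r/2}(\psi/\tilde c)(\ka\xi)$. By \eqref{scatter} we have $\widehat\mu=\psi\,c/\tilde c$ on $\mathcal R$.

Taking $\psi=1$, we see that $c/\tilde c$ extends to an element of $\calO$. By Lemma \ref{peel} it is bounded on $\lam_0+\ka Q^\vee+i\gra$. By the Phragm\'en-Lindel\"of principle it is bounded everywhere, and hence constant. Its value at $\lam_0$ is $1$. This proves (1), and (2) follows.\qed

\subsection{Proof of Theorem \ref{main}(3)}
The first assertion is Theorem \ref{inv}(2). In particular the $\gamma_\tau$ exist, and they form a semigroup because $S$ is injective.

By \S\ref{alcove} there is a positive element of $\calH_{\tau+\ep}$ whose transform is $\widehat{\mu_{\ep d}}$. By injectivity it equals $\gamma_\tau*\mu_{\ep d}$. Normalizing $\mu_{\ep d}$ and letting $\ep\to0$, we see that $\gamma_\tau\ge0$.

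The part of $\calH^\circ$ of degree $\tau$ is the union of the spaces $\gamma_\ep*\calH_{\tau-\ep}$. By Lemma \ref{basic}(1) and Theorem \ref{inv}(2), its image under $\mu\mapsto\widehat\mu$ is exactly $\bigcup_{a<\tau}\calO_a$. This gives the first isomorphism. Inverting the $\gamma_\tau$ gives the second.\qed

\begin{thebibliography}{BKP}
\bibitem[Ba]{Ba} G.~Baverez, \emph{Unitarising measures for Kac-Moody algebras}, arXiv:2602.06094.
\bibitem[BK1]{BK} A.~Braverman and D.~Kazhdan, \emph{The spherical Hecke algebra for affine Kac-Moody groups I}, Ann. of Math. 174 (2011), 1603--1642.
\bibitem[BK2]{BK2} A.~Braverman and D.~Kazhdan, \emph{Representations of affine Kac-Moody groups over local and global fields: a survey of some recent results}, arXiv:1205.0870.
\bibitem[BKP]{BKP} A.~Braverman, D.~Kazhdan and M.~Patnaik, \emph{Iwahori-Hecke algebras for $p$-adic loop groups}, Invent. Math. 204 (2016).
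\bibitem[Da]{Da} J.~Dadok, \emph{On the $C^\infty$ Chevalley's theorem}, Adv. Math. 44 (1982).
\bibitem[De]{De} M.~Defosseux, \emph{Kirillov-Frenkel character formula for loop groups, radial part and Brownian sheet}, Ann. Probab. 47 (2019), 1036--1055.
\bibitem[EFK]{EFK} P.~Etingof, I.~Frenkel and A.~Kirillov, Jr., \emph{Spherical functions on affine Lie groups}, Duke Math. J. 80 (1995).
\bibitem[Fr]{Fr} I.~Frenkel, \emph{Orbital theory for affine Lie algebras}, Invent. Math. 77 (1984), 301--352.
\bibitem[Ga1]{Ga1} H.~Garland, \emph{The arithmetic theory of loop groups}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Ga2]{Ga2} H.~Garland, \emph{Absolute convergence of Eisenstein series on loop groups}, Duke Math. J. 135 (2006).
\bibitem[GR]{GR} S.~Gaussent and G.~Rousseau, \emph{Spherical Hecke algebras for Kac-Moody groups over local fields}, Ann. of Math. 180 (2014), 1051--1087.
\bibitem[GW]{GW} R.~Goodman and N.~Wallach, \emph{Structure and unitary cocycle representations of loop groups and the group of diffeomorphisms of the circle}, J. Reine Angew. Math. 347 (1984).
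\bibitem[He]{He} S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem[H\"o]{Ho} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem[KP]{KP} V.~Kac and D.~Peterson, \emph{Regular functions on certain infinite-dimensional groups}, in: Arithmetic and geometry II, Birkh\"auser, 1983.
\bibitem[Ko]{Ko} S.~Kolb, \emph{Radial part calculations for $\widehat{\mathfrak{sl}}_2$ and the Heun KZB-heat equation}, arXiv:1310.0782.
\bibitem[MM]{MM} M.-P.~Malliavin and P.~Malliavin, \emph{Integration on loop groups I. Quasi invariant measures}, J. Funct. Anal. 93 (1990).
\bibitem[Pe]{Pe} V.~Peller, \emph{Hankel operators and their applications}, Springer, 2003.
\bibitem[Pi1]{Pi1} D.~Pickrell, \emph{Invariant measures for unitary groups associated to Kac-Moody Lie algebras}, Mem. Amer. Math. Soc. 146 (2000), no.~693.
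\bibitem[Pi2]{Pi2} D.~Pickrell, \emph{Notes on invariant measures for loop groups}, arXiv:2207.09913.
\bibitem[PS]{PS} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford Univ. Press, 1986.
\end{thebibliography}
\end{document}
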